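\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Z{{\mathbb Z}}
\def\one{{\bf 1}}
\def\vep{\varepsilon}
\def\oT{\overline T}
\def\proof{\noindent{\bf Proof. }}
\newcommand{\carn}{\hfill\rule{0.25cm}{0.25cm}\medskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{The coarsening length of the exclusion process\\
with random bond rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the totally asymmetric exclusion process on $\Z$ with i.i.d.\
bond rates whose smallest value is an isolated atom. The initial density
lies inside the flat part of the flux. We prove that at time $t$ the
system consists of domains of high and low density whose length is
$t/(\log t)^2$, up to powers of $\log\log t$. This establishes the dynamic
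exponent $z=1$ predicted by Krug, and shows that the predicted law
$t/\log t$ is too large by a logarithm. The main step is an estimate,
accurate to second order, for the probability that a finite piece of the
environment carries an unusually small current.
\end{abstract}

\section{Introduction}

Quenched disorder can destroy the homogeneous equilibria of a driven
particle system. Evans (1996) and Krug and Ferrari (1996) found this for
the exclusion process with rates attached to the particles, which is a
zero-range process with rates attached to the sites. Andjel, Ferrari,
Guiol and Landim (2000) proved that above the critical density this
zero-range process converges to its maximal invariant measure, the surplus
being held at ever more distant slow sites. Ferrari and Sisko (2007) and
Bahadoran, Mountford, Ravishankar and Saada (2017) treated more general
dynamics. The distance between the places where the surplus is held at
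time $t$ is the \emph{coarsening length}. For that model, whose equilibria
are explicit and whose bottlenecks are single sites, it was investigated
by Sepp\"al\"ainen and Krug (1999) and Grigorescu, Kang and
Sepp\"al\"ainen (2004).

Here we determine the coarsening length of the exclusion process with
rates attached to the bonds. Each bond of $\Z$ is independently \emph{slow}
with probability $p$, and then has rate $1$. Otherwise it is \emph{fast},
with a rate bounded away from $1$. A particle crosses the bond on its right
at the rate of that bond, provided the next site is empty. No formula for
the nontrivial equilibria is known, and the bottlenecks are collective
objects whose size grows with time.

Tripathy and Barma (1998) observed numerically that this system separates
into two phases for densities in an interval $(\rho_c,1-\rho_c)$, on which
the flux is constant. Sepp\"al\"ainen (1999) proved the hydrodynamic limit.
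The flat part of the flux was established by Bahadoran and Bodineau (2018)
for a class of dilute environments, and by Sly (2016) in general. Krug
(2000, formula (22)) predicted that the domains have length of order
$t/\log t$. To our knowledge the only rigorous information on this length
has been the bound $o(t)$ given by the hydrodynamic limit.

Our first result concerns bottlenecks. A run of $N$ slow bonds between two
reservoirs carries the current $\frac14+\frac3{8N}+O(N^{-2})$. Many other
arrangements of slow and fast bonds carry an equally small current, and
they cannot be solved exactly. We prove that they do not matter: a piece of
the environment which is as restrictive as $N$ slow bonds is very likely to
contain an unbroken run of $N-(\log N)^C$ slow bonds. We also prove that
such a bottleneck can be made worse by almost $N^{-2}$ at a small cost in
probability.

Our main result is that the coarsening length is $t/(\log t)^2$, up to
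powers of $\log\log t$. Somewhat shorter blocks have density $\rho_c$ or
$1-\rho_c$, and the environment decides which. Somewhat longer blocks still
have the initial density. The reason for the second logarithm is the
following. The worst bottlenecks of two neighboring regions of length $r$
are runs of order $\log r$ whose lengths nearly agree. Their currents
exceed $\frac14$ by order $1/\log r$, which is the quantity used in Krug's
argument. But they differ \emph{from each other} only by about
$1/(\log r)^2$, and it is this difference that fills or empties the region
between them. The same scale governs the wandering of the associated
directed polymer, in agreement with the prediction of Arsenin, Halpin-Healy
and Krug (1994) for columnar disorder.

We do not remove the powers of $\log\log t$, and we do not obtain a limit
law on the scale $t/(\log t)^2$ itself. Environments whose smallest rate is
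not an isolated atom are not covered.

Section 2 contains the definitions and the statements. In Section 3 we
prove the result on bottlenecks, and in Section 4 we deduce the coarsening
law. We use the last-passage and variational descriptions of the process
from Sepp\"al\"ainen (1999), and a coupling of exponential weights from Sly
(2016). Measuring a piece of the environment by the current of an open
system is an idea of Krug (2000) and of Bahadoran and Bodineau (2018).

\section{Notation and Results}

Fix $p\in(0,1)$ and $1<b\le B$. Let $\alpha=(\alpha_x)_{x\in\Z}$ be i.i.d.\
with
\[
\P(\alpha_0=1)=p,\qquad \P(b\le\alpha_0\le B)=1-p .
\]
Bond $x$ joins the sites $x$ and $x+1$. It carries a Poisson clock of rate
$\alpha_x$. When the clock rings, a particle at $x$ moves to $x+1$ if that
site is empty. This defines the process $\eta_t\in\{0,1\}^\Z$. We write
$\P$ for the joint law of the environment, the initial configuration and
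the clocks, and $\P^\alpha$, $\E^\alpha$ when $\alpha$ is fixed. Constants
may depend on the law of $\alpha_0$ and on the initial density. The letters
$C$ and $a$ denote large and small positive constants which may change from
line to line. Rounding to integers is left implicit when it is harmless.

The \emph{height} is defined by $H_0(0)=0$ and
\[
H_t(x)-H_t(x-1)=1-2\eta_t(x),
\]
with $H_t(x)$ increasing by $2$ whenever a particle crosses bond $x$.

Sepp\"al\"ainen (1999) proved that there is a continuous concave function
$f$ on $[0,1]$, symmetric about $\frac12$, with the following properties.
If $\eta_0$ has the product Bernoulli law of density $\sigma$, then
\begin{equation}\label{flux}
H_t(0)/t\to 2f(\sigma)\quad\mbox{in }L^1(\P).
\end{equation}
If $H_0(x)=|x|$, then for each $K>0$, as $r\to\infty$,
\begin{equation}\label{shape}
H_{Kr}(r)/r\to\max_{0\le\sigma\le1}\{1-2\sigma+2Kf(\sigma)\}
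\quad\mbox{in probability.}
\end{equation}
The maximum of $f$ is $\frac14$. By Sly (2016) it is attained exactly on an
interval $[\rho_c,1-\rho_c]$ with $0<\rho_c<\frac12$. We put
$\kappa=1-2\rho_c$.

Let $W$ be a finite interval of at least two bonds. The \emph{open system}
on $W$ uses only the clocks of $W$. Its first bond is fed by a full
reservoir and its last bond leads to an empty one. The \emph{capacity}
$c(W)$ is twice its stationary current, that is, the speed of its height.
If $W$ consists of $m$ slow bonds, the exact solution of Derrida, Domany
and Mukamel (1992) gives $c(W)=c_m$, where
\begin{equation}\label{exact}
c_m=\frac{m+1}{2m-1},\qquad g_m:=\frac1{c_m}=2-\frac3{m+1}.
\end{equation}
We use these expressions for real $m$ as well. The function $g$ is
increasing and concave.

\begin{theorem}\label{bottle}
There is $C_1>1$ such that the following holds for all large $N$. Let
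$n=(\log N)^{C_1}$, and let $W$ be an interval with $3N\le|W|\le N^{20}$.

\noindent{\rm(a)} The probability that $c(W)\le c_N$ while $W$ contains no
run of $N-n$ slow bonds is at most $p^N/N$. In particular
\begin{equation}\label{tail}
p^N\le\P(c(W)\le c_N)\le 2|W|\,p^{N-n}.
\end{equation}
{\rm(b)} If $c_{N+1}<u\le c_N$, then
\[
\P\Big(c(W)\le u-\frac1{nN^2}\Big)\ge\frac1n\,\P(c(W)\le u).
\]
\end{theorem}

To state the main result we set
\[
\xi(t)=\frac t{(\log t)^2},\qquad
\rho_t(r)=\frac1r\sum_{x=1}^r\eta_t(x).
\]

\begin{theorem}\label{main}
Let $\rho_c<\rho<1-\rho_c$, and let $\eta_0$ be product Bernoulli of
density $\rho$, independent of $\alpha$. There is $C$ such that the
following holds for integers $r=r(t)$, as $t\to\infty$.

\noindent{\rm(a)} If $t^{0.99}\le r\le\xi(t)(\log\log t)^{-C}$, then
$\rho_t(r)$ converges in law to
\[
\frac{1-\rho_c-\rho}{\kappa}\,\delta_{\rho_c}
+\frac{\rho-\rho_c}{\kappa}\,\delta_{1-\rho_c},
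\]
and $\rho_t(r)-\E^\alpha\rho_t(r)\to0$ in probability.

\noindent{\rm(b)} If $r\ge\xi(t)(\log\log t)^{C}$, then
$\rho_t(r)\to\rho$ in probability.
\end{theorem}

In particular, blocks of length $t/(\log t)^{3/2}$ are not phase separated,
which rules out the law $t/\log t$. The theorem also identifies the size of
the fluctuations of the number $J_t=H_t(0)/2$ of particles that have
crossed bond $0$.

\begin{corollary}\label{current}
In the setting of Theorem \ref{main} there is $C$ such that, with
probability tending to one,
\[
\Big|J_t-\frac t4-\frac{3\log(1/p)}8\,\frac t{\log t}\Big|
\le\xi(t)(\log\log t)^C ,
\]
while for any deterministic numbers $m_t$,
\[
\liminf_{t\to\infty}
\P\big(|J_t-m_t|\ge\xi(t)(\log\log t)^{-C}\big)\ge\tfrac12 .
\]
\end{corollary}

\section{Walls and bottlenecks}

This section proves Theorem \ref{bottle}. We replace fast bonds by
penalties in a homogeneous last-passage model. A large penalty acts as a
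wall, and then (\ref{exact}) applies. By convexity, a small penalty has at
least a proportional part of the effect of a wall.

Put independent exponential weights of rate $\alpha_x$ at the points
$(x,k)\in\Z^2$ with $x+k$ even. We call $x$ the column and $k$ the level. A
\emph{walk} goes up one level at each step, moving one column to the left
or to the right. Its \emph{weight} is the sum of the weights of its points,
the first one excluded. Given $\lambda:W\to{\mathbb R}$, its \emph{penalty}
is the sum of $\lambda(x)$ over the same points, and its \emph{score} is
weight minus penalty. Let $Y_s$ be the largest score of a walk in $W$ from
level $0$ to level $s$. By subadditivity,
\begin{equation}\label{G}
G^\alpha(W,\lambda):=\lim_{s\to\infty}\frac{\E^\alpha Y_s}s
=\inf_{s\ {\rm even}}\frac{\E^\alpha Y_s}s .
\end{equation}
This function is convex and nonincreasing in $\lambda$, and nondecreasing
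in $W$. In the open system, the time at which the height at $x$ passes from
$k$ to $k+2$ obeys the last-passage recursion for these walks. Hence
$G^\alpha(W,0)=1/c(W)$.

If $\alpha'\le\alpha$, then
\begin{equation}\label{sly}
G^\alpha(W,\lambda)\le G^{\alpha'}(W,\lambda+1/\alpha'-1/\alpha).
\end{equation}
Indeed, as in Sly (2016), a weight of rate $\alpha'_x$ is the sum of a
weight of rate $\alpha_x$ and an independent nonnegative variable of mean
$1/\alpha'_x-1/\alpha_x$. Averaging over these variables and using Jensen's
inequality gives (\ref{sly}). In particular $c(W)$ is nondecreasing in the
rates, and $c(W)>\frac12$.

We write $G$ without superscript when all rates equal $1$. If $S$ is the
set of fast bonds of $W$ and $\beta=1-1/b$, then
\begin{equation}\label{hom}
G^\alpha(W,\lambda)\le G(W,\lambda+\beta\one_S).
\end{equation}
For unit rates, $\lambda=0$, $|W|=m$ and $s$ even, we have
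\begin{equation}\label{mean}
g_ms\le\E Y_s\le g_m(s+m+1).
\end{equation}
The first bound is (\ref{G}). For the second, join the optimal walks of
successive blocks of $s$ levels, leaving $m$ or $m+1$ levels between
blocks.

Until the end of Lemma \ref{wall} all rates equal $1$. We need the
following standard estimate. Let $Z(h,s)$ be the largest weight of a walk
from $(0,0)$ to $(h,s)$, with $|h|\le s/2$, and let $1\le u\le s^{1/3}$.
Outside an event of probability $Ce^{-au}$,
\begin{equation}\label{kpz}
\big|Z(h,s)-s-\sqrt{s^2-h^2}\big|\le us^{1/3},
\end{equation}
and the optimal walk stays within distance $us^{2/3}$ of the segment
joining its endpoints. The first statement is due to Ledoux and Rider
(2010), and the second goes back to Basu, Sidoravicius and Sly (2014). See
Section 4 and Appendix C of Basu, Ganguly and Zhang (2021) for both.

\begin{lemma}\label{strip}
There is an absolute constant $C_0>1$ with the following property. Fix
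$\gamma>0$ and $0<\vep\le0.01$, and put $n_0=(\log N)^{C_0}$. For $N$
large, with probability at least $1-N^{-100}$, the statements below hold
throughout the box $[-N^{30},N^{30}]^2$. Here $V$ is any interval of $D$
columns, with $n_0\le D\le3N$.

\noindent{\rm(i)} A walk with $s\le N^2$ steps has weight at most
$2s+N^{0.7}$.

\noindent{\rm(ii)} A walk in $V$ with $s$ steps has weight at most
$g_{1.05D}\,s+D^{0.9}$.

\noindent{\rm(iii)} Two lattice points in the same column $x\in V$, which
are $s$ levels apart, are joined by a walk in $V$ of weight at least
\[
g_{0.95D}\,s-D^{0.9}-4\vep D\,\one\{{\rm dist}(x,V^c)\le\vep D\}.
\]
{\rm(iv)} Let $\lambda\ge0$ and $N/4\le m\le2N$. Suppose that a walk with
$s$ steps stays in an interval in which any $m$ consecutive columns have
$\sum\lambda(x)\ge\gamma N$. Then its weight minus half its penalty is at
most $g_{1.1m}\,s+N^{0.96}$.
\end{lemma}

\proof Call an event \emph{likely} if, for $D$ large, its probability is at
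least $1-\exp(-D^a)$, with $a$ absolute. We choose $C_0$ so that
$n_0^a\ge(\log N)^2$. Then any polynomial number in $N$ of likely events
can be imposed together. We apply (\ref{kpz}) with $u=D^{0.005}$ and obtain
two facts.

First, it is likely that every walk with $s\le2D^{1.6}$ steps from a given
point has weight at most $2s+D^{0.54}$. For $s\ge D^{1/2}$ and any $h$,
this follows from
\[
\P(Z(h,s)\ge2s+v)^2\le\P(Z(0,2s)\ge4s+2v),
\]
which is seen by continuing the walk with an independent reflected copy.
Shorter walks can be prolonged. The same argument with $u=N^{0.005}$ proves
(i).

Second, take two lattice points $s\le2D^{1.45}$ levels and $h$ columns
apart. Assume that $h=0$, or that $|h|\le2D$ and $s\ge D^{1.45}$. It is
likely that they are joined by a walk of weight at least $2s-5D^{0.55}$
which stays within $\vep D/2$ of the segment between them. (For
$s\le D^{1/2}$ any such walk will do.) We call these walks \emph{links}. A
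chain of vertical links returns to its column after any even number
$s\le2D^{1.6}$ of steps, with weight at least $2s-CD^{0.7}$.

Let $s_0$ and $s_1$ be the smallest even integers above $D^{1.6}$ and
$D^{1.45}$. For an interval $V'$ with $D/2\le|V'|\le D$, let $Y$ be the
largest weight of a walk in $V'$ across $s_0$ given levels. By the two
facts it is likely that $|Y-2s_0|\le CD^{0.7}$. Moreover
\begin{equation}\label{meanY}
g_{|V'|}s_0\le\E Y\le g_{1.03D}\,s_0+CD^{0.55}.
\end{equation}
The lower bound is (\ref{mean}). For the upper bound, join the optimal
walks of successive blocks by links of $s_1$ steps, using an arbitrary walk
when a link is missing. The resulting walk stays in an interval of at most
$1.03D$ columns, so its mean weight per step is at most $g_{1.03D}$.

Truncate $Y$ to $2s_0\pm CD^{0.7}$, which changes its mean by $o(1)$.
Hoeffding's inequality shows that the sum of $j$ independent truncated
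copies differs from its mean by at most
\begin{equation}\label{hoef}
0.01\,jD^{0.6}+\tfrac12D^{0.9},
\end{equation}
except with probability $2\exp(-aD^{0.1})$. We impose this for all the sums
used below.

To prove (ii), cut the walk into blocks of $s_0$ steps and a remainder.
Apply (\ref{meanY}) and (\ref{hoef}) to the blocks and the first fact to
the remainder. The errors proportional to $j$ are absorbed because
$(g_{1.05D}-g_{1.03D})s_0\ge0.05D^{0.6}$.

For (iii), suppose first that ${\rm dist}(x,V^c)>\vep D$, and let $V'$ be
the middle $0.97D$ columns of $V$. Alternate links of $s_1$ steps with
optimal walks of $s_0$ steps in $V'$ as long as there is room for a last
link back to $x$. Finish with a chain of vertical links. This walk stays in
$V$. It has the required weight by (\ref{meanY}), (\ref{hoef}) and
$(g_{0.97D}-g_{0.95D})s_0\ge0.05D^{0.6}$. If $x$ is closer to $V^c$, spend
the first and the last $\lceil\vep D\rceil$ steps going straight in and
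straight out. If $s$ is too small for this, the asserted bound is negative.

For (iv), cut the walk into pieces of $s_2=\lfloor N^{1.95}\rfloor$ steps
and a remainder. A piece which visits at most $m+1$ columns has weight at
most $g_{1.1m}s_2$, by (ii). Any other piece has penalty at least
$\gamma N$. By (i), its weight minus half its penalty is also at most
$g_{1.1m}s_2$, since $(2-g_{1.1m})s_2\le CN^{0.95}$. By (i) again, the
remainder contributes an excess of at most $CN^{0.95}$. \carn

From now on $|W|\le N^{20}$, and we translate $W$ into $[0,N^{20}]$. We
shall apply (\ref{G}) with an even $s_*$ close to $N^{25}$. The exceptional
event of Lemma \ref{strip} contributes $o(1)$ to $\E Y_{s_*}$, by the
Cauchy--Schwarz inequality. For instance, if the hypothesis of (iv) holds
on all of $W$, then
\begin{equation}\label{first}
G(W,\lambda)\le g_{1.1m}+N^{-3}.
\end{equation}

Let $I\subset W$ be an interval with $N/2\le|I|\le2N$, and let
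$0\le\lambda\le N$. For $z\in I$ put $e=\max I-z$ and
$\Lambda(d)=\sum_{z<x\le z+d}\lambda(x)$. We say that $z$ is a \emph{right
gate} of $I$ if the following two conditions hold.
\begin{itemize}
\item[(G1)] Any $\lfloor3|I|/4\rfloor$ consecutive columns of
$W\cap[z,\infty)$ have $\sum\lambda(x)\ge\gamma N$.
\item[(G2)] For each $d>e$ with $z+d\in W$, either
$\Lambda(d)\ge\gamma\max(d,n_0)$, or
\[
d\le3e,\qquad n_0/2\le e\le z-\min I,\qquad\Lambda(d)\ge e^{0.95}.
\]
\end{itemize}
Left gates are defined by reflection.

\begin{lemma}\label{wall}
Fix $\gamma\in(0,0.1)$ and let $N$ be large. If $I$ has a left gate $z'$
and a right gate $z\ge z'$, then $G(W,\lambda)\le g_{|I|}+N^{-3}$.
\end{lemma}

\proof Work on the event of Lemma \ref{strip} with $\vep=\gamma/20$. Take a
walk in $W$ from level $0$ to level $s_*$. Prolong it by at most $|W|$
steps at each end, so that it starts and ends in column $z$. Its score
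decreases by at most $2N|W|$.

Consider an excursion to the right of $z$ which leaves $I$, and let $z+d$
be its rightmost column. We claim that some walk in $I$ with the same
endpoints has a weight at least equal to the score of the excursion.

Suppose first that $d<\lfloor3|I|/4\rfloor$. Put $D'=\max(d+1,n_0)$ and
$D=\lceil1.2D'\rceil\le|I|$. Choose $V\subset I$ with $D$ columns,
containing $z$ as centrally as possible. Apply (ii) with width $D'$ to the
excursion, and (iii) in $V$. Since $1.05D'\le0.95D$, the replacement loses
a weight of at most
\[
2D^{0.9}+4\vep D\,\one\{{\rm dist}(z,V^c)\le\vep D\}.
\]
In the first case of (G2) this is at most $\gamma\max(d,n_0)$. In the
second case $D\le4e$, the indicator vanishes, and the loss is at most
$e^{0.95}$. In both cases the loss is at most $\Lambda(d)$, and the
excursion has paid at least $\Lambda(d)$.

Now suppose that $d\ge\lfloor3|I|/4\rfloor$. By (G1) the penalty of the
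excursion is at least $\gamma N$. By (iv) its score is at most
$g_{0.83|I|}\,s+N^{0.96}-\gamma N/2$, where $s$ is its number of steps.
This is less than the weight provided by (iii) with $V=I$. The claim
follows.

Treat the excursions to the left of $z'$ in the same way. As $z'\le z$, the
replaced excursions do not overlap. We obtain a walk in $I$ whose weight is
at least the score of the prolonged walk. By (\ref{mean}),
\[
\E Y_{s_*}\le g_{|I|}(s_*+4|W|)+2N|W|+1,
\]
and (\ref{G}) completes the proof. \carn

\noindent{\bf Proof of Theorem \ref{bottle}(a).} Call an interval of $m$
bonds \emph{sparse} if at most $m/A$ of them are fast. By Chernoff's bound
we can fix $A\ge1$ so large that this has probability at most $p^{0.99m}$
for every $m$. Put $\gamma=\beta/(200A)$.

We discard the event that $W$ contains one sparse interval, or two disjoint
ones, of total length at least $1.05N$. Its probability is at most
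$2|W|^4p^{1.03N}$. Assume now that $c(W)\le c_N$. By (\ref{hom}),
\begin{equation}\label{assume}
G(W,\beta\one_S)\ge g_N .
\end{equation}

\emph{The core.} Let $J$ be an interval of $W$ which maximizes
$|J|-A|S\cap J|$. By (\ref{first}) and (\ref{assume}), some interval of
$\lfloor0.9N\rfloor$ bonds has fewer than $N/(200A)$ fast ones. So the
maximum is at least $0.89N$. Consequently $J$ is sparse,
$0.89N\le|J|<1.05N$, and no interval of at least $0.16N$ bonds of
$W\setminus J$ is sparse. Maximality gives two further properties:
\begin{itemize}
\item every initial or final segment of $J$ is sparse;
\item every interval of $d$ bonds of $W\setminus J$ adjacent to $J$
contains at least $d/A$ fast bonds.
\end{itemize}

\emph{The effect of one wall.} Let $\lambda_0=\beta\one_{S\setminus J}$ and
$m_0=|J|+2n_0$. Let $I_0$ be the interval $J$ enlarged by $n_0$ on both
sides and intersected with $W$. The endpoints of $J$ are gates of $I_0$ for
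$\lambda_0$, in the first case of (G2). Hence
\begin{equation}\label{w0}
G(W,\lambda_0)\le g_{m_0}+N^{-3}.
\end{equation}
Define the \emph{depth} of $x\in J$ by $h(x)={\rm dist}(x,\Z\setminus J)$.
We claim that if $h=h(x)>n_0$, then
\begin{equation}\label{w1}
G(W,\lambda_0+h^{0.95}\one_{\{x\}})\le g_{m_0-h/10}+N^{-3}.
\end{equation}
By symmetry suppose that $x$ is in the right half of $J$. Let $I$ be the
part of $I_0$ up to $\max J-\lceil h/10\rceil$. The point $\min J$ is still
a left gate. We check that $z=x-1$ is a right gate. Here
$0.8h\le e\le0.9h$. For $e<d\le3e$ the second case of (G2) holds. For
$d>3e$ we have
\[
\Lambda(d)\ge\beta(d-h)/A\ge\gamma d .
\]
An interval as in (G1) has at most $|J|/2+2$ columns in $J$, and
$|I|\ge0.95|J|-2$. It therefore has at least $0.16N$ columns outside $J$,
which gives (G1). Lemma \ref{wall} proves (\ref{w1}).

\emph{Convexity.} Put $\theta_x=\beta h(x)^{-0.95}$. Let $h_*$ be the
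smallest integer, at least $n_0$, for which the set
\[
S'=\{x\in S\cap J:h(x)>h_*\}
\]
satisfies $\sum_{S'}\theta_x\le1$. Define
\[
X=\sum_{x\in S'}\theta_xh(x)=\beta\sum_{x\in S'}h(x)^{0.05}.
\]
At most two bonds have a given depth. So if $h_*$ is not the smallest
allowed value, then $\sum_{S'}\theta_x\ge\frac12$ and $X\ge h_*/2$. In all
cases $h_*\le n_0+1+2X$.

The penalty $\lambda_0+\beta\one_{S'}$ is at most $\beta\one_S$. It is the
convex combination of the penalties in (\ref{w1}), with weights $\theta_x$,
and of $\lambda_0$, with the remaining weight. By (\ref{assume}), the
convexity of $G$ and the concavity of $g$,
\[
g_N\le g_{m_0-X/10}+N^{-3}.
\]
Since $g_N-g_{N-1}>N^{-3}$, it follows that
\begin{equation}\label{long}
|J|\ge N-2n_0-1+X/10 .
\end{equation}

\emph{Counting.} Fix possible values of $J$, $h_*$ and $S'$. The two end
segments of $J$ of length $h_*$ must be sparse, and the bonds between them
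which are not in $S'$ must be slow. By (\ref{long}) and the bound on $h_*$,
this has probability at most
\[
p^{|J|-0.02h_*-|S'|}\le p^{N-3n_0+0.06X-|S'|}.
\]
For given $J$ and large $N$,
\[
\sum_{S'}p^{0.03X-|S'|}\le\prod_{x:\,h(x)>n_0}
\Big(1+p^{0.03\beta h(x)^{0.05}-1}\Big)\le2 .
\]
Put $n_1=n_0^{21}$, and suppose that $J$ contains a fast bond of depth at
least $n_1$. Either this bond belongs to $S'$ or $h_*\ge n_1$. In both
cases $X\ge\beta n_0^{1.05}$. The total probability of these possibilities
is therefore at most
\[
2|W|^3p^{N-3n_0+0.03\beta n_0^{1.05}}\le p^{N+n_0}.
\]
If there is no such bond, then by (\ref{long}) the interval $J$ contains a
run of $N-3n_1$ slow bonds.

We have proved the first assertion of (a) with $3n_1$ in place of $n$, and
we take $C_1=22C_0$. The upper bound in (\ref{tail}) follows by a union
bound. The lower bound holds because $c(W)\le c_N$ whenever $W$ contains
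$N$ consecutive slow bonds. \carn

\noindent{\bf Proof of Theorem \ref{bottle}(b).} The event $\{c(W)\le u\}$
has probability at least $p^{N+1}$. Put $n_2=4n_1$. Let $E$ be the part of
this event on which $W$ has a maximal slow run $R$, of length
$m\in[N-3n_1,2N]$, and no sparse interval of $n_2$ bonds disjoint from $R$.
By the proof of (a), the probability of the rest of the event is at most
\[
p^N/N+|W|p^{2N}+|W|^2p^{N-3n_1+0.99n_2}\le\tfrac12p^{N+1}.
\]
Thus $\P(E)\ge\frac12\P(c(W)\le u)$.

Fix $\alpha\in E$. Let $\partial R$ consist of the one or two bonds of $W$
adjacent to $R$, which are fast. Any $d$ consecutive bonds of $W\setminus
R$ include at least $(d-n_2)/A$ fast ones. So the endpoints of $R$ are
gates of $R$ for the penalty $\beta\one_S+n_2\one_{\partial R}$. Write
$\varphi(\lambda)=G^\alpha(W,\lambda)$. By (\ref{hom}) and Lemma
\ref{wall},
\[
\varphi(n_2\one_{\partial R})\le g_m+N^{-3}.
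\]
Let $\alpha^x$ be the environment in which bond $x$ has been made slow. We
claim that for some $x\in\partial R$,
\begin{equation}\label{flip}
G^{\alpha^x}(W,0)\ge\varphi(0)+\frac\beta{40n_2N^2}.
\end{equation}
If $\varphi(0)\le g_m+N^{-2}/10$, any $x\in\partial R$ will do, because
$G^{\alpha^x}(W,0)\ge g_{m+1}\ge g_m+N^{-2}/2$. Otherwise convexity gives
\begin{align*}
\max_{x\in\partial R}\varphi(-\beta\one_{\{x\}})-\varphi(0)
&\ge\varphi(-\tfrac\beta2\one_{\partial R})-\varphi(0)\\
&\ge\frac\beta{2n_2}\big[\varphi(0)-\varphi(n_2\one_{\partial R})\big]
\ge\frac\beta{40n_2N^2}.
\end{align*}
Since $\varphi(-\beta\one_{\{x\}})\le G^{\alpha^x}(W,0)$ by (\ref{sly}),
the claim is proved.

Let $E'=\{c(W)\le u-1/(nN^2)\}$. As $G^{\alpha^x}(W,0)<2$, (\ref{flip})
implies $\alpha^x\in E'$. The environment $\alpha^x$ has in $W$ exactly one
maximal slow run longer than $N/2$, and $x$ lies in this run within
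distance $n_2$ of one of its ends. Hence an environment in $E'$ arises in
this way for at most $2n_2+2$ values of $x$. Summing over $x$ and using the
independence of $\alpha_x$ from the other rates, we get
\[
\P(E)\le\frac{2n_2+2}p\,\P(E').
\]
This proves (b). \carn

\section{Coarsening}

We keep the hypotheses of Theorem \ref{main}, and say that an event holds
\emph{w.h.p.}\ if its $\P$-probability tends to one as $t\to\infty$. Put
\[
\ell=\log t,\qquad N=\lfloor\ell/\log(1/p)\rfloor,\qquad
n=(\log N)^{C_1}.
\]
Everything follows from the next lemma. Its third assertion says that from
a typical point the height descends with the maximal slope $\kappa$, over a
long distance, on at least one side.

\begin{lemma}\label{key}
There is $C$ such that for every $\vep>0$ and $r=r(t)$ the following hold
w.h.p.

\noindent{\rm(a)} $|H_t(0)-c_Nt|\le\xi(t)(\log\ell)^C$.

\noindent{\rm(b)} $|H_t(r)-H_t(0)|\le(\kappa+\vep)r$, if
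$t^{0.99}\le r\le\xi(t)$.

\noindent{\rm(c)} $\min\{H_t(r),H_t(-r)\}\le H_t(0)-(\kappa-\vep)r$, if
$t^{0.99}\le r\le\xi(t)(\log\ell)^{-C}$.

\noindent{\rm(d)} For $|x|\le t$, $H_t(x)$ is within $2t^{2/3}$ of a
function of $(\alpha,x,t)$.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{main} and Corollary \ref{current}.} We
use the constant $C+1$ in the theorem. The variable $H_t(r)-H_0(r)$ has the
law of $H_t(0)$, and the difference of the two is
$2r(\rho_0(r)-\rho_t(r))$. So part (b) of the theorem follows from Lemma
\ref{key}(a) and the law of large numbers for $\rho_0(r)$.

For part (a), consider the slopes
\[
\sigma_j=\frac{H_t(jr)-H_t((j-1)r)}r,\qquad j\in\Z .
\]
They form a bounded stationary sequence of mean $1-2\rho$. Take any
subsequential limit in law, again denoted by $(\sigma_j)$. By Lemma
\ref{key}(b), $|\sigma_j|\le\kappa$. Apply Lemma \ref{key}(c) with $Kr$ in
place of $r$, for every integer $K$. We find that almost surely, for every
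$j$, either $\sigma_i=-\kappa$ for all $i>j$, or $\sigma_i=\kappa$ for all
$i\le j$. By stationarity there is no first index with
$\sigma_i\ne\kappa$. Hence the sequence is identically $\kappa$ or
identically $-\kappa$. The mean determines the two probabilities, and
$\sigma_1=1-2\rho_t(r)$ gives the stated limit law. By Lemma \ref{key}(d),
the bounded variable $\rho_t(r)$ is w.h.p.\ within $o(1)$ of a function of
$\alpha$. This gives the last assertion of part (a).

The first statement of the corollary is Lemma \ref{key}(a) together with
(\ref{exact}). For the second, take the largest $r$ allowed in Theorem
\ref{main}(a). The numbers of particles that have crossed the bonds $0$ and
$r$ have the same law, and w.h.p.\ they differ by at least $ar$. So w.h.p.\
one of them is at distance at least $ar/2$ from $m_t$. It remains to
increase $C$. \carn

To prove Lemma \ref{key} we use the variational description of the height.
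A \emph{path} is a curve in space-time, directed upwards in time, made of
finitely many vertical segments at integer positions and horizontal
segments. Its \emph{cost} is its horizontal length plus twice the number of
rings on its vertical segments, each segment being open at the bottom and
closed at the top. For an interval $W$, let $T_W(x,s;y,s')$ be the least
cost of a path in $W$ from $(x,s)$ to $(y,s')$, and put
\[
\oT_W(x,y,s)=\E^\alpha T_W(x,0;y,s).
\]
The subscript is omitted when $W=\Z$.

A ring at $x$ replaces $H(x)$ by $1+\min\{H(x-1),H(x+1)\}$. It follows that
\begin{equation}\label{var}
H_{s'}(y)=\min_x\{H_s(x)+T(x,s;y,s')\}.
\end{equation}
Indeed, $H$ increases along a path by at most its cost. Equality holds for
the path obtained by going backwards from $(y,s')$ and moving to a lower
neighbor at each ring of the current position. We call this path the
\emph{geodesic} from $(y,s')$. Formula (\ref{var}) also holds for the open
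system on $W$, with $T_W$. In particular $T(0,0;r,Kr)$ is the height in
(\ref{shape}).

Concatenation and time reversal give
\begin{equation}\label{sub}
\oT(x,z,s+s')\le\oT(x,y,s)+\oT(y,z,s'),\qquad
\oT_W(x,y,s)=\oT_W(y,x,s).
\end{equation}
For finite $W$ and $x,y\in W$,
\begin{equation}\label{cap}
c(W)s\le\oT_W(x,y,s)\le c(W)s+2|W| .
\end{equation}
To see this, let $H$ be the height of the stationary open system. Then
\[
H_s(y)-H_0(x)\le T_W(x,0;y,s)\le H_s(y)-H_0(y)+2|W| .
\]
Take expectations. For the lower bound, add the inequality with $x$ and $y$
exchanged and use the symmetry in (\ref{sub}).

The next estimate is a version of the martingale bound of Kesten (1993).

\begin{lemma}\label{conc}
For all $\alpha$, all intervals $W$, finite or not, all $x,y\in W$ and all
$s,v>0$,
\[
\P^\alpha\big(|T_W(x,0;y,s)-\oT_W(x,y,s)|>v\big)
\le2\exp\Big(-\frac{av^2}{s+v+1}\Big).
\]
\end{lemma}

\proof Write $T$ for the cost in question. Divide $(0,s]$ into at most
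$s+1$ slabs of duration at most one, and let ${\cal F}_k$ be generated by
the first $k$ slabs. Let $T^0$ be the least cost when the rings of slab $k$
are erased. An optimal path for $T^0$ can be chosen, independently of these
rings, so that it stays at one position $z$ during the slab. If $N_k(z)$
counts the rings at $z$ in the slab, then $0\le T-T^0\le2N_k(z)$. Therefore
\[
0\le\E^\alpha[T-T^0\mid{\cal F}_k]\le2\sum_x\pi(x)N_k(x),
\]
where $\pi$ is the conditional law of $z$ given ${\cal F}_{k-1}$. Since
$T^0$ does not depend on slab $k$, Jensen's inequality shows that the
differences of the martingale $\E^\alpha[T\mid{\cal F}_k]$ have uniformly
bounded conditional exponential moments. Bernstein's inequality for
martingales gives the result. \carn

We next bound the cost of horizontal motion. The construction of invariant
measures by averaging is standard; compare Bahadoran, Guiol, Ravishankar
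and Saada (2014).

\begin{lemma}\label{calib}
There is a stationary sequence $u_x=u_x(\alpha)\in[0,1]$ of mean $\kappa$
such that almost surely, for all $x\le y$ and $s\ge0$,
\[
\oT(x,y,s)\ge\frac s2+\sum_{x<z\le y}u_z .
\]
\end{lemma}

\proof Start from the Bernoulli measures of densities $\rho_c$ and
$1-\rho_c$. Average the two joint laws of $(\alpha,\eta_s)$ over
$s\in[0,s_k]$, and take limits along a common sequence $s_k\to\infty$. The
limits are invariant under translations and under the dynamics. Given
$\alpha$, they are invariant measures $\mu^-_\alpha$ and $\mu^+_\alpha$.
Their mean occupation numbers satisfy $\rho^-_z\le\rho^+_z$ by
attractiveness, and have averages $\rho_c$ and $1-\rho_c$.

Under $\mu^\pm_\alpha$ the mean speed of the height is the same at all
bonds. By (\ref{var}) and (\ref{cap}) it is at most $\inf_Wc(W)=\frac12$.
By (\ref{flux}) its average over $\alpha$ is $\frac12$. So it equals
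$\frac12$ almost surely. Taking expectations in (\ref{var}) under the two
measures gives
\[
\oT(x,y,s)\ge\frac s2+\sum_{x<z\le y}(1-2\rho^-_z),\qquad
\oT(y,x,s)\ge\frac s2+\sum_{x<z\le y}(2\rho^+_z-1).
\]
Average these inequalities, use (\ref{sub}), and put
$u_z=\rho_z^+-\rho_z^-$. \carn

Set $L=5Bt$, $q=\lceil\ell^9\rceil$ and $M=\lceil\ell^{12}\rceil$.
Partition $\Z$ into \emph{cells} of $M$ consecutive bonds. A \emph{window}
is the union of two consecutive cells. For a path $\pi$, let $c(\pi)$ be
the minimum of $\frac12+\ell^{-0.9}$ and of the capacities of the windows
which $\pi$ meets.

The following facts hold w.h.p., and we assume them from now on. First, all
geodesics from points of $[-3Bt,3Bt]\times[0,t]$ stay in $[-L,L]$, and
their portions between consecutive multiples of $q$ have horizontal
diameter at most $4Bq$. This is because a geodesic moves only at rings, and
all rates are at most $B$. Second, for all $x,y\in[-L,L]$ and $0\le s\le
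s'\le t$,
\begin{gather}
|T(x,s;y,s')-\oT(x,y,s'-s)|\le t^{2/3},\label{unif}\\
|H_0(y)-H_0(x)-(1-2\rho)(y-x)|\le t^{2/3}.\label{init}
\end{gather}
For (\ref{unif}), apply Lemma \ref{conc} at integer times, and note that no
clock in the box rings more than $\ell$ times in a unit time interval.

\begin{lemma}\label{lower}
Fix $\vep>0$. W.h.p., every portion $\pi$ of one of these geodesics, going
from $x$ to $y$ in time $\tau$, has cost at least
\[
(c(\pi)-\ell^{-3})\,\tau+(\kappa-\vep)|x-y|-t^{0.9}.
\]
\end{lemma}

\proof Cut $\pi$ at the multiples of $q$. The incomplete pieces at its two
ends account for an error $O(q)$, so we consider only complete pieces. By
Lemma \ref{conc} and a union bound we may assume that, in each of the time
slabs, $T_V\ge\oT_V-\ell\sqrt q$ for all cells and windows $V$ meeting
$[-L,L]$ and all endpoints in $V$. Note that $\ell\sqrt q\le\ell^{-3}q$.
Each piece lies in a window. So by (\ref{cap}) it costs at least
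$(c(\pi)-\ell^{-3})q$.

Put $N'=\lceil\ell^{0.7}\rceil$. Call a cell \emph{deep} if it belongs to a
window of capacity at most $c_{N'}$. By (\ref{tail}), a given cell is deep
with probability tending to zero. Let $\bar u_z$ be the conditional
expectation of $u_z$ given the rates in the cell of $z$.

Consider a piece which lies in a single cell $V$ that is not deep. Let
$x'\le y'$ be its two endpoints, in spatial order. We have
$\oT_V(x',y',q)\ge c_{N'}q$. Also $\oT_V\ge\oT$, and $\oT_V$ depends only
on the rates in $V$. Conditioning Lemma \ref{calib} on these rates gives
\[
\oT_V(x',y',q)\ge\frac q2+\sum_{x'<z\le y'}\bar u_z .
\]
Combine the two bounds with weights $w=2\ell^{-0.2}$ and $1-w$. Since
$w(c_{N'}-\frac12)\ge\ell^{-0.9}$, the piece costs at least
\[
(c(\pi)-\ell^{-3})q+(1-w)\sum_{x'<z\le y'}\bar u_z .
\]
Every other piece lies in the set $F$ formed by the deep cells and the
points within distance $4Bq$ of a boundary between cells. Put $\tilde
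u_z=\bar u_z\one\{z\notin F\}$. Then the last bound holds for \emph{all}
pieces with $\tilde u$ in place of $\bar u$. As $\tilde u\ge0$, the cost of
$\pi$ is at least
\[
(c(\pi)-\ell^{-3})\tau+(1-w)\sum_{x\wedge y<z\le x\vee y}\tilde u_z-Cq .
\]
The sums of $\tilde u$ over the cells are identically distributed and
$2$-dependent. They lie in $[0,M]$ and have mean $(\kappa-o(1))M$. By
Hoeffding's inequality, w.h.p.\ the sum in the last display is at least
$(\kappa-\vep/2)|x-y|-t^{0.8}$ for all $x,y\in[-L,L]$. \carn

\noindent{\bf Proof of Lemma \ref{key}.} We may take
$\vep<\kappa-|1-2\rho|$. Let $\pi$ be the geodesic from $(x,s)$ down to
time $0$, where $|x|\le3Bt$ and $s\le t$. Lemma \ref{lower} and
(\ref{init}) give
\begin{equation}\label{low}
H_s(x)\ge H_0(x)+(c(\pi)-\ell^{-3})s-2t^{0.9}.
\end{equation}
In the other direction, let $V$ be an interval contained in $[-d,d]$, with
$d\le L$. Going from $0$ to $V$, staying there and coming back, we get from
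(\ref{cap}) and (\ref{unif})
\begin{equation}\label{up}
H_t(0)\le c(V)t+2d+2|V|+t^{2/3}.
\end{equation}

\emph{Proof of} (a). W.h.p.\ there is a run of $N-n$ slow bonds within
distance $t\ell^{-3}$ of the origin. So (\ref{up}) gives $H_t(0)\le
c_{N-n}t+3t\ell^{-3}$. By (\ref{tail}) and a union bound, w.h.p.\ all
windows meeting $[-L,L]$ have capacity above $c_{N+3n}$. So (\ref{low})
gives $H_t(0)\ge c_{N+3n}t-2t\ell^{-3}$. Since
$c_{N-n}-c_{N+3n}\le Cn\ell^{-2}$, assertion (a) follows.

\emph{Proof of} (b). As $K\to\infty$, the limit in (\ref{shape}) minus
$K/2$ decreases to $\kappa$. We can therefore fix $K$ such that, with
$s=Kr$, w.h.p.
\begin{equation}\label{cross}
T(0,t-s;r,t)\le s/2+(\kappa+\vep/2)r .
\end{equation}
Let $z$ be the position at time $s$ of the geodesic from $(0,t)$. W.h.p.\
$|z|\le3Bt$. Using (\ref{low}) with $c(\pi)\ge\frac12$, and then
(\ref{unif}), we obtain
\begin{align*}
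H_t(0)&=H_s(z)+T(z,s;0,t)\\
&\ge H_0(z)+s/2+T(z,0;0,t-s)-o(r)\\
&\ge H_{t-s}(0)+s/2-o(r).
\end{align*}
With (\ref{var}) and (\ref{cross}), this gives
$H_t(r)\le H_t(0)+(\kappa+\vep)r$. The opposite bound follows in the same
way, exchanging the roles of $0$ and $r$.

\emph{Proof of} (c). Let $W$ be a window, and let $u$ be the smallest
number with
\[
\P(c(W)\le u)\ge\frac M{r\log\ell}.
\]
Then w.h.p.\ all windows meeting $[-r,r]$ have capacity at least $u$. By
(\ref{tail}), $u\in(c_{m+1},c_m]$ for some $m\in[0.9N,1.1N]$. In particular
$u\le\frac12+\ell^{-0.9}$. Theorem \ref{bottle}(b) gives
\[
\P(c(W)\le u-\delta)\ge\frac M{2nr\log\ell},\qquad
\delta:=\frac1{3nN^2}.
\]
Disjoint windows are independent. So w.h.p.\ some window contained in
$[-d,d]$, where $d=nr(\log\ell)^2$, has capacity at most $u-\delta$. If $C$
is large enough, then $d=o(\delta t)$. Also $\ell^{-3}=o(\delta)$.

Let $\pi$ be the geodesic from $(0,t)$. Comparing (\ref{low}) with
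(\ref{up}), we find
\[
c':=c(\pi)\le u-\delta/2\le u-\ell^{-3}.
\]
Thus $\pi$ meets a window $W'$ of capacity $c'$, and $W'$ is disjoint from
$[-r,r]$. Follow $\pi$ backwards from $(0,t)$. Let $(z,t-\tau)$ be its
first point with $|z|=r$, and let $(z',s')$ be a point of $\pi$ with $z'\in
W'$. Then $s'\le t-\tau$. The portion of $\pi$ from $(z,t-\tau)$ to $(0,t)$
meets only windows of capacity at least $u$. By Lemma \ref{lower}, applied
with $\vep/2$,
\begin{equation}\label{down}
H_t(0)\ge H_{t-\tau}(z)+c'\tau+(\kappa-\vep/2)r-t^{0.9}.
\end{equation}
To bound $H_t(z)$, we spend the additional time $\tau$ in $W'$. By
(\ref{var}), (\ref{unif}), (\ref{sub}) and (\ref{cap}),
\begin{align*}
H_t(z)&\le H_{s'}(z')+\oT(z',z',\tau)+\oT(z',z,t-\tau-s')+t^{2/3}\\
&\le H_{s'}(z')+T(z',s';z,t-\tau)+c'\tau+4M+2t^{2/3}\\
&=H_{t-\tau}(z)+c'\tau+4M+2t^{2/3}.
\end{align*}
The equality holds because both points lie on the geodesic. Together with
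(\ref{down}), this proves (c).

\emph{Proof of} (d). By (\ref{var}), (\ref{unif}) and (\ref{init}),
$H_t(x)$ is within $2t^{2/3}$ of
\[
\min_{|y|\le L}\{(1-2\rho)y+\oT(y,x,t)\},
\]
which depends only on $(\alpha,x,t)$. \carn

\noindent{\bf Remark.} The proof also gives the wandering of the geodesic
from $(0,t)$. By the proof of (c), it reaches distance
$\xi(t)(\log\log t)^{-C}$ w.h.p. Conversely, cut it at a point $z$ farthest
from the origin and apply Lemma \ref{lower} to the two parts. With
(\ref{init}) this yields
\[
H_t(0)\ge c_{N+3n}t+(\kappa-\vep-|1-2\rho|)\,|z|-2t\ell^{-3}.
\]
By Lemma \ref{key}(a), $|z|\le\xi(t)(\log\log t)^C$ w.h.p., after
increasing $C$.

\section*{References}

\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Andjel, E.D., Ferrari, P.A., Guiol, H., Landim, C. (2000).
Convergence to the maximal invariant measure for a zero-range process with
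random rates. \emph{Stochastic Process. Appl.} 90, 67--81.
\item Arsenin, I., Halpin-Healy, T., Krug, J. (1994). Competing effects of
point versus columnar defects on the roughening of directed polymers in
random media. \emph{Phys. Rev. E} 49, R3561.
\item Bahadoran, C., Bodineau, T. (2018). Quantitative estimates for the
flux of TASEP with dilute site disorder. \emph{Electron. J. Probab.} 23;
arXiv:1602.06718.
\item Bahadoran, C., Guiol, H., Ravishankar, K., Saada, E. (2014). Euler
hydrodynamics for attractive particle systems in random environment.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50, 403--424.
\item Bahadoran, C., Mountford, T., Ravishankar, K., Saada, E. (2017).
Supercritical behavior of asymmetric zero-range process with sitewise
disorder. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53, 766--801.
\item Basu, R., Ganguly, S., Zhang, L. (2021). Temporal correlation in last
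passage percolation with flat initial condition via Brownian comparison.
\emph{Comm. Math. Phys.} 383, 1805--1888.
\item Basu, R., Sidoravicius, V., Sly, A. (2014). Last passage percolation
with a defect line and the solution of the slow bond problem.
arXiv:1408.3464.
\item Derrida, B., Domany, E., Mukamel, D. (1992). An exact solution of a
one-dimensional asymmetric exclusion model with open boundaries. \emph{J.
Statist. Phys.} 69, 667--687.
\item Evans, M.R. (1996). Bose--Einstein condensation in disordered
exclusion models and relation to traffic flow. \emph{Europhys. Lett.} 36,
13--18.
\item Ferrari, P.A., Sisko, V.V. (2007). Escape of mass in zero-range
processes with random rates. \emph{IMS Lecture Notes Monogr. Ser.} 55,
108--120.
\item Grigorescu, I., Kang, M., Sepp\"al\"ainen, T. (2004). Behavior
dominated by slow particles in a disordered asymmetric exclusion process.
\emph{Ann. Appl. Probab.} 14, 1577--1602.
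\item Kesten, H. (1993). On the speed of convergence in first-passage
percolation. \emph{Ann. Appl. Probab.} 3, 296--338.
\item Krug, J. (2000). Phase separation in disordered exclusion models.
\emph{Braz. J. Phys.} 30, 97--104.
\item Krug, J., Ferrari, P.A. (1996). Phase transitions in driven diffusive
systems with random rates. \emph{J. Phys. A} 29, L465--L471.
\item Ledoux, M., Rider, B. (2010). Small deviations for beta ensembles.
\emph{Electron. J. Probab.} 15, 1319--1343.
\item Sepp\"al\"ainen, T. (1999). Existence of hydrodynamics for the
totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.} 27,
361--415.
\item Sepp\"al\"ainen, T., Krug, J. (1999). Hydrodynamics and platoon
formation for a totally asymmetric exclusion model with particlewise
disorder. \emph{J. Statist. Phys.} 95, 525--567.
\item Sly, A. (2016). Note on the flux for TASEP with general disorder.
arXiv:1609.06589.
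\item Tripathy, G., Barma, M. (1998). Driven lattice gases with quenched
disorder: exact results and different macroscopic regimes. \emph{Phys. Rev.
E} 58, 1911--1926.
\end{list}

\end{document}
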